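\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\slp}{sl}

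\begin{document}

\title[Modularity of Trianguline Representations]{On the Modularity of Trianguline Galois Representations with Arbitrary Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an odd, irreducible, finitely ramified 2-dimensional $\ell$-adic representation of $G_\Q$ which is trianguline at $\ell$ comes, up to twist, from an overconvergent cusp form of finite slope. Both the prime $\ell$ and the residual representation are arbitrary. For strongly irreducible representations of any totally real field, we obtain the analogous conclusion after a finite totally real base change.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $\ell$, and let $\cO$ be the ring of integers in a finite extension of $\Q_\ell$. We consider continuous representations
\[ \rho: G_\Q \to GL_2(\cO) \]
and ask when $\rho \simeq \rho_f$ for an $\ell$-adic cusp form $f$. The main theorem of Goins \cite{Go} gives a sufficient condition for odd $\ell$. It requires that $\rho$ be ordinary and finitely ramified, and that $\overline\rho$ be modular, wildly ramified at $\ell$, and absolutely irreducible over $\Q(\sqrt{(-1)^{(\ell-1)/2}\,\ell})$.

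Ordinary representations account only for forms of slope zero. Kisin \cite{K03} showed that if $f$ is overconvergent of finite slope then $\rho_f$ is, in the later language of Colmez, \emph{trianguline} at $\ell$. This means that its $(\varphi,\Gamma)$-module over the Robba ring is an extension of two modules $\cR(\delta)$ of rank one. Kisin also conjectured a converse, now called the overconvergent Fontaine--Mazur conjecture. Our main result proves it for irreducible $\rho$, with no condition on $\ell$ or $\overline\rho$.

\begin{intro}\label{A}
For $\ell$ any prime, let $\rho: G_\Q \to GL_2(\cO)$ be a continuous representation such that
\begin{enumerate}
\item $\rho$ is trianguline at $\ell$ and ramified at finitely many primes;
\item $\rho$ is odd and irreducible over $\overline\Q_\ell$.
\end{enumerate}
Then $\rho$ is a twist of $\rho_f$ for an overconvergent cuspidal eigenform $f$ of finite slope, whose tame level is the prime-to-$\ell$ conductor of $\rho$. If $\rho|_{G_\ell}$ has an unramified quotient of rank one, then no twist is needed and $f$ may be taken ordinary.
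\end{intro}

Our second result concerns totally real fields, in which $\ell$ may ramify arbitrarily.

\begin{intro}\label{B}
For $\ell$ any prime and $F$ any totally real field, let $\rho: G_F \to GL_2(\cO)$ be a continuous representation such that
\begin{enumerate}
\item $\rho$ is trianguline at each place above $\ell$ and ramified at finitely many places;
\item $\rho$ is totally odd, and is irreducible over $\overline\Q_\ell$ on every open subgroup.
\end{enumerate}
Then there is a finite totally real extension $F'/F$ such that a twist of $\rho|_{G_{F'}}$ is attached to an overconvergent eigenform of finite slope on a totally definite quaternion algebra over $F'$.
\end{intro}

We do not descend from $F'$ to $F$. Proposition \ref{family} reduces that problem to the classical Fontaine--Mazur conjecture over $F$.

The closest earlier result is due to Emerton \cite{Em11}. He proved the trianguline statement over $\Q$ for odd $\ell$, when $\overline\rho$ is irreducible over $\Q(\zeta_\ell)$ and satisfies a condition at $\ell$. Bellovin \cite{Be} proves a trianguline lifting theorem under Taylor--Wiles hypotheses, and \cite{BHS1} relates such theorems to crystalline lifting conjectures. Small residual images are treated in \cite{SW, Pan, Zh, OA1, OA2}, where the conclusion is either classical modularity of de Rham representations or (potential) occurrence in a completed Hecke algebra. Where the latter is known over $\Q$, the local Langlands correspondence for $GL_2(\Q_\ell)$ suggests another route to Theorem \ref{A}. No such correspondence is available for Theorem \ref{B}. The last step in our proof of Theorem \ref{A} quotes the classical conjecture over $\Q$, whose final cases are in the preprints \cite{Zh, OA1}. Theorem \ref{B} does not use them.

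The proofs place $\rho$ in a family and follow the family to weight 2. This could fail if the family degenerated to a representation over $k[[t]]$, with $k$ finite. We exclude that by a lifting theorem which assumes a congruence modulo $t^n$ in place of a large residual image, with $n$ independent of the base field. Deep congruences were used in this way by Khare \cite{Kh}. Thorne \cite{Th} recently obtained potential modularity for ordinary representations of weight 2 without residual hypotheses, and Theorem \ref{two} is a result of that kind. We also borrow auxiliary primes adapted to a local field of coefficients from \cite{SW, Pan, NT}, lifting with bounded denominators from \cite{FKP}, a device for $\ell=2$ from \cite{KW}, and the comparison with weight 2 in characteristic $\ell$ from \cite{EGPZ}. Fredholm series were used to find points of weight 2 on automorphic eigenvarieties in \cite{JN}.

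Section 2 contains the local theory. Section 3 proves the lifting theorem and applies it in weight 2. Section 4 constructs the global families, and section 5 proves the two theorems.

\tableofcontents

\section{Trianguline Deformations}

Fix a finite extension $K/\Q_\ell$. The goal of this section is to show that trianguline representations with bounded parameters are uniformly bounded modulo $\ell$. Throughout the paper, points of rigid spaces are classical points, and coefficient fields are enlarged when necessary.

\subsection{Parameters}

We use the conventions of \cite{BHS3}: uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\eps$ has weight 1 at each embedding $\sigma: K \to \overline\Q_\ell$. Fix $\psi = \eps\chi$ with $\chi$ of finite order, and let $r$ be a 2-dimensional representation of $G_K$ with determinant $\psi$. A character $\delta$ of $K^\times$ is a \emph{parameter} of $r$ if $\cR(\delta)$ is a saturated submodule of $D_{\rm rig}(r)$.

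Put $\slp(\delta) = v(\delta(\ell))$, where $v(\ell)=1$. The saturation of a nonzero map $\cR(\delta) \to D_{\rm rig}(r)$ gives a parameter $\delta'$ with
\begin{equation}\label{sat}
\delta = \delta' \prod_\sigma \sigma^{a_\sigma}, \qquad a_\sigma \in \Z_{\geq 0}, \qquad 0 \leq \slp(\delta') = \slp(\delta) - \sum_\sigma a_\sigma.
\end{equation}

The framed trianguline variety $X_{\rm tri}$ is equidimensional of dimension $4+3[K:\Q_\ell]$, and the trianguline representations with regular parameters form a dense Zariski open subset \cite[\S 2.2]{BHS1}. Let $X_K$ be its fiber at the determinant $\psi$. Its components have dimension at least $3+2[K:\Q_\ell]$, and its germ at a point $(r,\delta)$ does not depend on the lattice chosen in $r$. At every point there is a nonzero map $\cR(\delta) \to D_{\rm rig}(r)$, and the $\sigma$-Sen weights of $r$ are $w_\sigma = \wt_\sigma(\delta)$ and $1-w_\sigma$; see \cite{BHS1, KPX}. Hence
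\begin{equation}\label{jump}
a_\sigma \in \{0,\, 2w_\sigma-1\} \quad \text{on } X_K.
\end{equation}

Call $\delta$ \emph{arithmetic} if on units it equals $\xi\prod\sigma^{w_\sigma}$, where the $w_\sigma$ are positive integers and $\xi$ has finite order with $\xi^2 \neq \chi$. Such a $\delta$ has \emph{weight 2} if every $w_\sigma=1$. It is \emph{small} if $\slp(\delta) < 2w_\sigma-1$ for every $\sigma$. By \eqref{sat} and \eqref{jump}, a small $\delta$ on $X_K$ is a parameter. A representation with an arithmetic parameter is de Rham, because its weights are strictly dominant. It is even potentially crystalline, because its two inertial characters differ.

\begin{proposition}\label{local}
\begin{enumerate}
\item If $\delta$ is a parameter of $r$, then $(r,\delta) \in X_K$.
\item Each point $x \in X_K$ of weight 2 has a neighborhood in which any two small points whose characters agree on units lie on one geometrically irreducible component of a potentially crystalline lifting ring with determinant $\psi$.
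\end{enumerate}
\end{proposition}

\begin{proof}
For (1), compare \cite{Fr}. Near $\delta^2/\psi$, the cohomology of the universal module of rank one is a perfect complex $C^0 \to C^1 \to C^2$ compatible with base change \cite[\S 4.4]{KPX}, and we may take $C^2$ of rank at most 1. The 1-cocycles are thus cut out by at most one equation in a vector bundle over a base of dimension at least 2. Irregular characters are isolated, so no component of the space of cocycles lies above one. This space carries a family of extensions through $D_{\rm rig}(r)$. Near that point the family comes from Galois representations \cite[Theorem 0.2]{KL}, which proves (1).

For (2) we use \cite[Theorem 1.5 and \S 3.7]{BHS3}. For some $m$, the completion of $X_{\rm tri} \times \mathbb A^m$ at $(x,0)$ is formally smooth over a completion of a product indexed by $\sigma$. Each factor is a component of the variety classifying an endomorphism of a plane with two stable lines. Up to constants, the weights are the eigenvalues on the first line and on its quotient.

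Move the first line to $(1,0)$, and write the endomorphism as $\mat ab0{a'}$. A line $(y,1)$ is stable when $b=(a'-a)y$, and a line $(1,z)$ is stable when $z(a-a'+bz)=0$. So the completion is regular, with a system of parameters containing for each $\sigma$ either $a,a'$, or else $a,b,z$ with $a'=a+bz$. By Artin approximation we may take these parameters to be convergent.

On a small polydisc, the fibers of the weight map are therefore products of discs and curves $bz=\text{constant}$, and are geometrically connected. We may assume that the slope is constant there and that the weights determine the characters on units. Twisting by a square root close to 1 makes the determinant $\psi$. The two given points now lie in a connected family of potentially crystalline representations of fixed type. The corresponding lifting ring has regular generic fiber \cite{K08}, so (2) follows.
\end{proof}

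\subsection{Bounded Representations}

Let $\Gamma = \text{Gal}(K(\mu_{\ell^\infty})/K)$. Let $\mathbf C$ be the tilt of $\mathbb C_\ell$, and $\mathbf E^+ \subset \mathbf C$ the ring of integers in the field of norms. Write $\pi$ both for $[\underline\zeta]-1$ and for its reduction, and normalize $v^\flat(\pi)=1$.

For a finite $\mathbb F_\ell[G_K]$-module $\overline T$, put $\Lambda = \cO_{\mathbf C}\otimes\overline T$. Let $D(\overline T) \subset \mathbf C\otimes\overline T$ be Fontaine's $(\varphi,\Gamma)$-module, and put $D^+ = D(\overline T)\cap\Lambda$. We call $\overline T$ \emph{$h$-bounded} if $D(\overline T)$ has a $(\varphi,\Gamma)$-stable $\mathbf E^+$-lattice $\fM$ such that
\[ \pi^h\fM \subset \varphi^*\fM, \qquad (\gamma-1)\fM \subset \pi\fM \quad \text{whenever } \eps(\gamma)\equiv 1 \bmod \ell^h. \]
Taking intersections and images shows that this property passes to subquotients of finite direct sums. It also implies
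\begin{equation}\label{sandwich}
\pi^h D^+ \subset \fM \subset D^+.
\end{equation}
Indeed, $\fM\subset\Lambda$ because its $\varphi$-orbits are bounded. If $b$ is minimal with $\pi^b\Lambda\subset\cO_{\mathbf C}\fM$, then $\ell b\leq b+h$, so $b\leq h$.

\begin{proposition}\label{bounded}
Let $U$ be an affinoid in the space of characters of $K^\times$. There is an $h$ such that $T/\ell T$ is $h$-bounded whenever $T$ is a stable lattice in a representation $V$ with determinant $\psi$ and a parameter in $U$.
\end{proposition}

\begin{proof}
In this proof, constants are independent of $V$, of $T$, and of the coefficient field $L$.

\emph{Uniform Models.} Put $v_s(\sum\ell^i[x_i]) = \min_i(i+sv^\flat(x_i))$. Let $\widetilde\cR^s$ be the extended Robba ring defined by the $v_{s'}$ for $0<s'\leq s$, and let $\cR^s\subset\widetilde\cR^s$ be the Robba ring of $K$. For small $s$, the latter is a ring of Laurent series over an unramified field, and $v_s$ is a Gauss valuation \cite[\S 7]{Co}.

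By \cite[\S 4.4]{KPX}, finitely many cocycles over $U$ span $H^1(\cR(\delta^2/\psi))$ for all $\delta$ in a dense Zariski open subset. Noetherian induction then gives a constant $s$ such that every $D_{\rm rig}(V)$ descends to an extension $D^s$ of the rank one models over $\cR^s\otimes L$. We take $s$ small and irrational.

The comparison $\widetilde\cR^{s'}\otimes D^s = \widetilde\cR^{s'}\otimes V$ holds for small $s'$. Applying $\varphi^{-1}$ repeatedly shows that it holds for $s'=s$. Thus $v_s$ and the norm defined by $T$ give a Galois-invariant tensor product valuation $w$ on this module.

\emph{Estimates on a Circle.} Let $\cF_m$ be the $v_s$-completion of $\varphi^{-m}(\cR^{s/\ell^m})\otimes L$. Since $s$ is irrational, it is a finite product of valued fields, indexed independently of $m$. We work on one factor at a time. Put $D_m=\cF_m\otimes D^s$ and $\pi_m=\varphi^{-m}(\pi)$.

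For large $n$, take $\gamma\in\Gamma$ with $\eps(\gamma)=1+\ell^n$. Write $z\in\cF_m$ as $\sum_{0\leq j<\ell^{m-n}}z_j(1+\pi_m)^j$ with $z_j\in\cF_n$. We need the Tate--Sen estimates
\begin{equation}\label{TS}
v_s(z_j)\geq v_s(z)-c, \qquad\qquad v_s(\gamma z-z)\leq v_s(z)+c \quad\text{if } z_0=0,
\end{equation}
where $c$ is a constant independent of $m$ and $n$.

We recall why they hold. For $K=\Q_\ell$, the powers $\pi_m^j$ are orthogonal over $\cF_n$ and have valuations in $[0,s)$. This gives the first estimate. The kernel of $z\mapsto z_0$ is the sum of the $\gamma$-stable spaces $(1+\pi_{m+1})^i\cF_m$ for $m\geq n$ and $0<i<\ell$. On $\cF_m$, the operator $\gamma-1$ raises valuations by at least $s(\ell^n-1)/\ell^m$, while $(\gamma-1)(1+\pi_{m+1})^i$ has the smaller valuation $s\ell^{n-1}/\ell^m$. This gives the second. For general $K$, fix a basis of $\cR^s$ over the ring for $\Q_\ell$. Coordinates are given by traces, so they determine $v_s$ up to a constant, and $\gamma$ moves the basis arbitrarily little for large $n$.

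By continuity of $\Gamma$ on generators of the rank one families over $U$, we can fix a constant $n$ such that $D_0$ has a basis with
\[ \gamma e_1=u_1e_1, \qquad \gamma e_2=u_2(e_2+be_1), \qquad v_s(u_i-1)>c, \]
where $u_1,u_2,b\in\cF_0$. Scale the basis by powers of $\ell$ so that
\[ 0\leq w(e_1)<1, \qquad 0<\sup_{z\in\bigcup\cF_m}w(e_2+ze_1)\leq 1. \]
Choose $z$ with $w(e_2+ze_1)\geq0$, and put $u=u_1/u_2$. Invariance of $w$ gives $v_s(b+u\gamma z-z)\geq-1$. Removing the component in $\cF_n$ and using \eqref{TS}, we find $v_s(z-z_0)\geq-1-2c$. Hence $e_2'=e_2+z_0e_1\in D_n$ has $w(e_2')\geq-1-2c$.

Together with the bound on the supremum, this shows that $w(a_1e_1+a_2e_2')$ differs from $\min v_s(a_i)$ by at most a constant, for $a_i$ in any $\cF_m$. There are two consequences.
\begin{enumerate}
\item[(i)] If $y=\sum y_j(1+\pi_m)^j$ with $y_j\in D_n$, then $w(y_j)\geq w(y)-c'$ for a constant $c'$.
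\item[(ii)] On $D_n$, the operators $(\gamma-1)^N$ tend to zero for $w$, uniformly in $V$ and $T$.
\end{enumerate}
For (ii), note that $\gamma-1$ is triangular and bounded in the basis $e_1,e_2'$, and is uniformly contracting on both graded pieces.

\emph{Reduction Modulo $\ell$.} Put $\overline T=T/\ell T$. By the theorem of Cherbonnier and Colmez, a basis of $D(\overline T)$ lifts to the integral overconvergent module $D^\dagger(T)$. Let $x$ be one of the lifts. For all large $m$, we have $\varphi^{-m}x\in D_m$ and $w(\varphi^{-m}x)\geq-1$. Write
\[ x=\sum_{0\leq j<\ell^{m-n}}(1+\pi)^j\varphi^{m-n}(x_j), \qquad x_j\in D^\dagger(T)\cap(\cR^{s/\ell^n}\otimes D^s). \]
By (i), $w(\varphi^{-n}x_j)\geq-1-c'$.

An integral overconvergent $y\in\widetilde\cR^s$ satisfies $v_s(y)\leq sv^\flat(\overline y)$. Indeed, if $\overline y\neq0$ then equality holds for small $s$, and $v_s(y)$ is concave in $s$. Applying this to coordinates and using (ii), we obtain constants $a$ and $N$ with
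\[ \overline x_j\in\pi^{-a}D^+, \qquad (\gamma-1)^N\overline x_j\in\pi^2D^+. \]

Let $\mathfrak N$ be the $\mathbf E^+$-span of all the $\overline x_j$, as $x$ and $m$ vary. For every large $m$, the module $\varphi^{m-n}(\cO_{\mathbf C}\mathfrak N)$ contains our fixed basis. Hence $\pi\Lambda\subset\cO_{\mathbf C}\mathfrak N$. It follows that $\pi D^+\subset\mathfrak N\subset\pi^{-a}D^+$ and $\pi^{a+1}\Lambda\subset\cO_{\mathbf C}D^+$. Therefore $\pi^{\ell(a+1)}D^+\subset\varphi^*D^+$.

Finally, enlarge $N$ to a power of $\ell$ with $(\gamma^N-1)\pi^{-1}\mathbf E^+\subset\pi^{a+1}\mathbf E^+$. Then $\gamma^N-1=(\gamma-1)^N$ carries $\pi^{-1}\mathfrak N$, and so $D^+$, into $\pi D^+$. We may thus take $\fM=D^+$.
\end{proof}

\subsection{Coefficients of Characteristic $\ell$}

Let $k$ be a finite field of characteristic $\ell$. Call a representation \emph{potentially Barsotti--Tate} if, over a finite extension of $K$, it is a specialization of the $\Z_\ell$-flat ring of crystalline lifts with weights $\{0,1\}$ and determinant $\eps$. This makes sense over $k[[t]]$.

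\begin{proposition}\label{BT}
Let $r:G_K\to GL_2(k[[t]])$ have determinant of finite order. If every $r/t^j$ is $h$-bounded, then $r$ is potentially Barsotti--Tate.
\end{proposition}

\begin{proof}
Put $P=\varprojlim D^+(r/t^j)$. It is $t$-adically complete and $t$-torsion free, and $P/tP$ embeds in $D^+(r/t)$. By \eqref{sandwich} and compactness, the image contains $\pi^hD^+(r/t)$. So $P$ is finite free over $\mathbf E^+[[t]]$, and $(P/t^j)[1/\pi]=D(r/t^j)$.

Passing to the limit also gives $\pi^{2h}P\subset\varphi^*P$. For each $i$, an open subgroup of $\Gamma$ depending only on $h$ and $i$ acts trivially on every $\fM/\pi^{h+i}\fM$. It then acts trivially on $P/\pi^iP$, after shrinking it to fix $\pi$ to high order. Thus $P[1/\pi]$ is an \'etale $(\varphi,\Gamma)$-module with coefficients in the \emph{discrete} ring $k[[t]]$.

We obtain a map from $\text{Spec}\,k[[t]]$ to the Emerton--Gee stack \cite{EG}, which factors through the reduced substack. That substack is contained in a potentially semistable substack with weights $\{0,1\}$, by \cite[Proposition 3.1.2]{EGPZ}. Passing to versal rings \cite[\S 4.8]{EG}, we see that $r$ lies on a component of a potentially semistable lifting ring with these weights.

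Extend $K$ so that the component is semistable and $\det r=\overline\eps$. After adjoining a square root to the ring, an unramified twist makes its determinant $\eps$ without changing $r$. If the component is crystalline, we are done. Otherwise $r$ is a quadratic twist of an extension of $1$ by $\overline\eps$. It then has finite image, and so becomes the reduction of $\eps\oplus1$ over a further extension.
\end{proof}

\section{Modularity Criteria}

In this section we prove a lifting theorem with no residual hypothesis. Let $F_0$ be totally real. Let $E$ be a local field of characteristic $0$ or $\ell$, with integers $A$, uniformizer $t$, and residue field $k$ of characteristic $\ell$. Fix a continuous, finitely ramified representation
\[ \rho_0:G_{F_0}\to GL_2(A), \qquad \det\rho_0=\eps. \]
We assume that it is \emph{large}, meaning that the Zariski closure of its image contains $SL_2$. We write $\ad$ for its adjoint representation of rank 4. A \emph{modular} representation is one attached, up to Tate twist, to a cuspidal Hilbert eigenform with all weights at least 2.

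\subsection{Auxiliary Primes}

For a finite totally real $F/F_0$, put $F_{(N)}=F(\mu_{\ell^{N+1}})$ and $F_\infty=\bigcup F_{(N)}$. If $E$ has characteristic 2, we follow \cite{KW} and adjoin to $F_{(N)}$ the $2^N$th roots of $u=2+\zeta+\zeta^{-1}$ as well. Here $\zeta$ has maximal 2-power order subject to $u\in F_0$.

Call $F$ \emph{admissible} if it is linearly disjoint from the compositum of $F_{0,\infty}$ with the field cut out by $\rho_0$. The Galois group of this compositum is finitely generated and virtually pro-$\ell$, so its Frattini subgroup is open. Admissibility therefore amounts to disjointness from one finite extension. In particular, there are solvable admissible extensions with arbitrarily large completions at finitely many finite places. Modularity ascends and descends along them \cite[Lemma 1.3]{BLGHT}.

The letter $c$ now denotes constants depending only on $\rho_0$, which we increase finitely many times.

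\begin{proposition}\label{primes}
After a finite extension of $E$, there is a $c$ with the following property. Let $F$ be admissible, and let $S$ be a finite set of places containing those above $\ell\infty$ and those where $\rho_0$ ramifies. Given $m$ and $N\geq 2$, there is a set $Q$ of places outside $S$, of cardinality independent of $N$, such that
\begin{enumerate}
\item each $q\in Q$ splits in $F_{(N)}$, and the eigenvalues of $\rho_0({\rm Frob}_q)$ lie in $A$ and have difference dividing $t^c$;
\item if $j\leq m$ and $\xi\in H^1(G_{F,S},\ad(1)/t^j)$ vanishes at $Q$, then $t^c\xi$ is a scalar class inflated from ${\rm Gal}(F_\infty/F)$, and is zero unless $E$ has characteristic 2;
\item in characteristic 2, the group $\mathcal G_Q$ of the maximal abelian 2-extension unramified outside $Q$ and split at $S$ is a product of $\#Q-\#S+2$ cyclic groups of order at least $2^N$.
\end{enumerate}
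\end{proposition}

\begin{proof}
Put $H=G_{F_\infty}$. Its image under $\rho_0$ is Zariski dense in $SL_2$ and does not depend on $F$. Call $g\in H$ \emph{good} if $(\tr\rho_0(g))^2-4$ divides $t^{c_0}$. By density and compactness, we can choose $c_0$ so that every $g\in H$ admits a good $h$ with $gh$ and $gh^{-1}$ good and with $\tr\rho_0(h)$ dividing $t^{c_0}$. In particular, the good elements generate $H$. By Krasner's lemma, their eigenvalues lie in one finite extension of $E$. We replace $E$ by it.

Suppose that a cocycle $\xi$ of $H$ is a coboundary on the closed subgroup generated by each good element. The infinitesimal deformation $(1+\epsilon\xi)\rho_0$ then has constant characteristic polynomial on good elements, so its determinant is 1. The identity
\[ \tr(gh)+\tr(gh^{-1})=\tr(g)\tr(h) \]
shows that the derivation $\partial=t^{c}\xi\rho_0$ of $A[H]$ has trace zero.

If $\rho_0(a)=0$, then $\tr(\partial(a)\rho_0(b))=\tr\partial(ab)=0$ for all $b$. Since $\rho_0(A[H])$ is a fixed order in $M_2(E)$, a fixed multiple of $\partial$ descends to this order. A further fixed multiple is inner, because $M_2(E)$ is separable. Hence a fixed power of $t$ kills the class of $\xi$.

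Only finitely many classes occur in (2). For each one that is nontrivial on some good element, choose a place whose Frobenius approximates that element closely. This gives (1). A class vanishing at all these places has a fixed multiple inflated from $\text{Gal}(F_\infty/F)$. The $H$-invariants of $\ad/t^j$ are scalar up to a fixed power of $t$, which gives the first part of (2). If the characteristic is not 2, complex conjugation is central in $\text{Gal}(F_\infty/F)$ and acts on $A(1)$ by $-1$. So 2 kills the scalar classes.

For (3), add places detecting the quadratic characters of $G_{F,S}$ which are nontrivial on $H$. The maximal abelian subextension of $F_\infty/F$ is $F(\mu_{2^\infty})$, since it contains $\sqrt u$ while $F(u^{1/4})$ is not normal. The undetected characters thus form a space of dimension 2. The Greenberg--Wiles formula gives $\dim\mathcal G_Q/2\mathcal G_Q=\#Q-\#S+2$.

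On the other hand, $\mathcal G_Q$ contains the 2-part of the quotient of $\prod_qk(q)^\times$ by the $S$-units. The 2-adic completion of the $S$-units has $\#S$ generators, two of which may be taken to be $-1$ and $u$. These two are $2^N$th powers at $Q$. So $\mathcal G_Q$ has at least $\#Q-\#S+2$ cyclic factors of order at least $2^N$.
\end{proof}

\subsection{Lifting Along Deep Congruences}

Let $F$ be admissible, and let $A_1$ be the ring of integers in a finite extension of $\Q_\ell$. We consider finitely ramified representations $\rho_i:G_F\to GL_2(A_i)$ with determinant $\eps$, for $i=1,2$, in one of two situations.
\begin{enumerate}
\item[(a)] $E$ has characteristic 0, $A\subset A_1=A_2$, and $\rho_1\equiv\rho_2\equiv\rho_0\bmod t^n$. We put $\cO=A_1$, and may enlarge it.
\item[(b)] $E$ has characteristic $\ell$, $A_2=A$, and $\rho_2=\rho_0|_{G_F}$. The representation $\rho_1$ has weights $\{0,1\}$, and $\rho_1\equiv\rho_2$ under an isomorphism $A_1/t_1^n\simeq A/t^n$ taking a uniformizer $t_1$ to $t$. We put $\cO=W(k)$.
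\end{enumerate}
Call the $\rho_i$ \emph{linked} if at each finite place $\nu$, after a finite extension of $F_\nu$, both are specializations of one flat, geometrically integral quotient $C_\nu$ of the lifting $\cO$-algebra with determinant $\eps$. For $\nu\mid\ell$ we require $C_\nu$ to be crystalline with fixed weights.

\begin{theorem}\label{lift}
There is an $n$, depending only on $\rho_0$, with the following property. If $\rho_1$ is modular and is linked to $\rho_2$, then situation {\rm(b)} does not occur, and in situation {\rm(a)} the representation $\rho_2$ is modular.
\end{theorem}

\begin{proof}
We take $n$ large compared with the constants $c$ below. There are three steps: we join the $\rho_i$ by local families, we approximate these by global families, and we transport an eigenform along the latter.

\emph{A Connecting Ring.} Let $S$ contain the places above $\ell\infty$, the ramified places of $\rho_0,\rho_1,\rho_2$, and one further place. Make a solvable admissible base change, so that $[F:\Q]$ is even and, at the finite places of $S$, the $C_\nu$ are defined and $\rho_0$ is trivial modulo $t^n$.

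If $\rho_0$ is trivial at a real place, so that $E$ has characteristic 2, let $C_\nu$ classify the lifts of complex conjugation with trace 0 and determinant $-1$. The completed tensor product $C$ of all these rings is a domain \cite[Lemma 3.3]{BLGHT}. It has points $x_i:C\to A_i$. We extend them to a complete Noetherian local domain $B$ containing an element $\tau$.

In situation (a), put $\tau=t$ and replace $C$ by its normalization. Its rigid generic fiber is connected. So for large $M$, both points lie in one connected component of the open set $|\fm_C^M|<|t|^n$. Let $B$ be the corresponding irreducible component of $C[[\fm_C^M/t^n]]$. After another solvable base change, the universal local representations at the finite places of $S$ are trivial modulo $\fm_C^M$, and hence modulo $\tau^nB$.

In situation (b), let $\tau$ be a variable with $x_1(\tau)=t_1$ and $x_2(\tau)=t$. Let $B$ be the completion of the graded ring $C[\tau,\fm_C/\tau^{n-1}]$ at $(\tau,\fm_C/\tau^{n-1})$. Its elements are Laurent series $\sum b_j\tau^j$, with $b_j\in\fm_C^{\lceil-j/(n-1)\rceil}$ for $j<0$. For a real valuation of $C$ centered at $\fm_C$, they all converge on a circle of radius slightly less than 1. The Gauss norm on that circle shows that $B$ is a domain.

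In both situations $\ell\in\tau B$, and $B/\tau^{n-1}$ is an $A$-algebra with $t\mapsto\tau$. Adjoin power series variables so that the image of $B$ in $A_1\times A_2$ contains $\tau(A_1\times A_2)$. Put $\fp_i=\ker x_i$ and $I=\fp_1\cap\fp_2$, so that $I\cap\tau^jB=\tau^jI$. There is then a continuous \emph{function} $f:G_{F,S}\to GL_2(B)$ which specializes to both $\rho_i$ and is congruent to $\rho_0$ modulo $\tau^{n-1}$.

For each $\nu\in S$ we have a representation $r_\nu:G_\nu\to GL_2(B)$ with determinant $\eps$ and $r_\nu\equiv f\bmod\tau^{n-c}I$. It comes from $C_\nu$, except at the real places where $\rho_0$ is not scalar. There the equations $\tr=0$ and $\det=-1$ are smooth over $E$, and Hensel's lemma supplies $r_\nu$.

\emph{Approximate Global Families.} Take $Q$ from Proposition \ref{primes}, with $m$ to be fixed below and $N$ very large. Put $G=G_{F,S\cup Q}$. For $q\in Q$, choose an arithmetic Frobenius lift $\phi_q$ and a generator $\iota_q$ of tame inertia.

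Suppose that, modulo $\tau^jI$, the function $f$ is a homomorphism on $G$ and agrees on each $G_\nu$ with a conjugate of $r_\nu$. Initially $j=n-c$. The errors in these identities, divided by $\tau^j$, define a class $o$ in $H^2$ of
\[ \text{Cone}\Bigl(C^\bullet(G,W)\to\bigoplus_{\nu\in S}C^\bullet(G_\nu,W)\Bigr)[-1], \qquad W=\ad\otimes_AI/\tau^mI. \]
We claim that $t^co=0$ when $j+m\leq N$, with $c$ independent of $m$.

First restrict to $q\in Q$, and put $\Phi=f(\phi_q)$ and $\Psi=f(\iota_q)$. Since $\Psi\equiv1\bmod\tau I$, we have $\Psi^{\mathbf Nq-1}\equiv1\bmod\tau^NI$. So $\Phi$ and $\Psi$ commute modulo $\tau^jI$. The matrix
\[ \Psi-\frac{[\Phi,[\Phi,\Psi]]}{(\tr\Phi)^2-4\det\Phi} \]
commutes with $\Phi$ exactly, where brackets are Lie brackets, and it is congruent to $\Psi$ modulo $\tau^{j-c}I$. With $\Phi$ it defines a homomorphism on $G_q$ modulo $\tau^NI$. Hence $t^co$ vanishes at $Q$.

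The profinite module $I/\tau^mI$ is a product of cyclic $A/t^m$-modules, which we treat one at a time. By Poitou--Tate duality, $t^co$ is now a functional on the classes $\xi$ of Proposition \ref{primes}(2). This proves the claim unless $E$ has characteristic 2.

In that case it suffices to show $\tr o=0$, since the trace is dual to the inclusion of scalars. Now $\tr o$ is the obstruction to lifting the character $\theta=\eps^{-1}\det f$ of $\mathcal G_Q$ from $B/\tau^jI$ to $B/\tau^{j+m}I$. Its values lie in $1+\tau I$. By Proposition \ref{primes}(3), we may lift them arbitrarily on generators. The claim follows.

Take $m=c+1$. Correct $f$ and the conjugating matrices by $\tau^{j-c}$ times a cochain with coboundary $t^co$. This improves $j$ to $j+1$, since the quadratic terms lie in $\tau^{2(j-c)}I$. It preserves the specializations $\rho_i$, as well as the congruence to $\rho_0$ modulo $\tau^{n-2c}$. We iterate until $j=N-m$.

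By Hensel's lemma, $f(\phi_q)$ has eigenvalues $\alpha_q,\beta_q\in B$. A column of $f(\phi_q)-\beta_q$, divided by a bounded power of $\tau$, is a unimodular eigenvector. So after a bounded loss of precision, $f|_{G_q}$ is abelian and is upper triangular in some basis.

We next twist by $\theta^{-1/2}$. Unless $E$ has characteristic 2, the binomial series gives this root. In characteristic 2, pass to a subsequence of $N$ along which the values of $\theta$ on the generators of $\mathcal G_Q$ converge in $B$. Adjoin square roots of the limits. Replace $B$ by a component of the resulting ring through the point above $x_1$ where these roots equal 1. The component is finite over $B$ and dominates it. So it also has a point above $x_2$, where the roots necessarily equal 1.

After renumbering, we have for each $N$ a set $Q$ of fixed cardinality and a representation
\[ \rho_Q:G_{F,S\cup Q}\to GL_2(B_N), \qquad B_N=B/\fm_B^N. \]
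It has determinant $\eps$ and specializes to both $\rho_i$. It is conjugate to $r_\nu$ at $\nu\in S$, and it is abelian and triangular at $Q$.

\emph{Construction of Eigenvectors.} From now on, ``bounded'' means bounded independently of $N$. Transfer the form giving $\rho_1$ to the definite quaternion algebra which is split at all finite places. Choose a level, maximal above $\ell$ and outside $S$, whose isotropy groups are trivial modulo the center.

Let $M_Q$ be the module of $\cO$-valued forms of the same weight, with trivial central character and the usual Taylor--Wiles level at $Q$, localized at $\tr\overline\rho_0$. It is free over $\cO[\Delta_Q]$, where $\Delta_Q$ is the $\ell$-part of $\prod k(q)^\times$. If $\fa$ is the augmentation ideal, then $M_Q/\fa M_Q$ is the module with Iwahori level at $Q$.

For $\nu\mid\ell$, let $\mathfrak b_\nu\subset\Z_\ell[[G_\nu]]$ be the annihilator of all crystalline representations with weights in a fixed interval containing those of $\rho_1$. Let $R_Q$ be the $\cO[\Delta_Q]$-algebra generated by the universal pseudocharacter $T$ of $G$ with determinant $\eps$ \cite{Ch} and by variables $U_q$, subject to the relations
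\begin{gather*}
T(g\,\mathfrak b_\nu)=0, \qquad d_q\,(U_qU_q'-\mathbf Nq)=0,\\
d_q\,T\Bigl(g\bigl((U_q-U_q')\iota_q-\langle\iota_q\rangle(\phi_q-U_q')+\langle\iota_q\rangle^{-1}(\phi_q-U_q)\bigr)\Bigr)=0
\end{gather*}
for all $g\in G$. Here $\langle\iota_q\rangle\in\Delta_Q$ is given by class field theory, and
\[ U_q'=T(\phi_q)-U_q, \qquad d_q=T(\phi_q)^2-(1+\mathbf Nq)^2. \]

The relations at $q$ hold for commuting triangular matrices, so $\rho_Q$ gives a map $R_Q\to B_N$. Moreover $R_Q$ acts on $M_Q$. Indeed, on principal series at $q$ the relations express local-global compatibility, while $d_q$ kills the special and the one-dimensional representations.

The pseudocharacter factors through an extension of a fixed finite group by a pro-$\ell$ group, and this extension has a bounded number of generators. So $R_Q$ has a bounded number $e$ of topological generators.

The point $x_1$ of $R_\emptyset[1/\ell]$ is isolated and reduced. To see this, note that a tangent vector is an infinitesimal deformation of $\rho_1$ killed by the $\mathfrak b_\nu$. Locally above $\ell$, its finite quotients are subquotients of crystalline lattices with bounded weights, so it is crystalline by \cite{Liu}. At the other places $H^1=H^1_f$, because cusp forms are generic. Finally $H^1_f(F,\ad^0\rho_1)=0$, which holds for every Hilbert eigenform of regular weight without complex multiplication \cite{NT}. For $n$ large, $\rho_1$ is not dihedral.

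So some $y_0\in R_\emptyset\otimes A_1$ annihilates $\ker x_1$ and has $x_1(y_0)\neq0$. Lift it to $R_Q\otimes A_1$. Modulo $\fa$, the element $d_q(U_q-U_q')$ kills every $T(g(\iota_q-1))$. Hence
\[ y_1=y_0\prod_{q\in Q}d_q^2\,(U_q-U_q')\,(U_q-x_1(\beta_q)) \]
annihilates the kernel of $x_1$ on $(R_Q/\fa)\otimes A_1$. The valuation of $x_1(y_1)$ is bounded.

Consider the free $B_N$-module $P=M_Q\otimes_{\cO[\Delta_Q]}B_N$. Let $\mathcal A$ be the image of $R_Q\otimes B_N$ in $\text{End}(P)\times B_N$, and let $\mathcal I$ be the kernel of $\mathcal A\to B_N$. This ideal has $e$ generators, and a lift of $y_1$ carries it into $\fp_1\mathcal I$. The determinant trick gives $y\in\mathcal A$ with $y\mathcal I=0$ and $y\equiv y_1^e\bmod\fp_1$.

Apply $y$ to a lift of a primitive eigenvector for $x_1$ in $(M_Q/\fa M_Q)\otimes A_1$. We obtain $z\in P$ on which $R_Q$ acts through $B_N$. Let $\fc_N\subset B$ be generated by $\fm_B^N$ and the coordinates of $z$. Then $x_1(\fc_N)$ contains $x_1(y_1)^e$. Along a subsequence, the $\fc_N$ therefore converge $\fm_B$-adically to a nonzero ideal $\fc$.

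Now let $h_0\in R_\emptyset$ annihilate $M_\emptyset$. A lift of $h_0$, multiplied by $\prod d_q$, annihilates $M_Q/\fa M_Q$, as one checks after inverting $\ell$. Let $h_N\in B$ lift its image in $B_N$. Applying it to $z$ gives $h_N\fc_N\subset\fp_2\fc_N+\fm_B^N$. A limit $h$ of the $h_N$ thus satisfies
\[ h\,\fc\subset\fp_2\,\fc. \]
Since $B$ is a domain and $\fc\neq0$, Nakayama's lemma at $\fp_2$ forces $x_2(h)=0$. The $x_2(d_q)$ have bounded valuation, so $x_2(h_0)=0$.

Thus $\tr\rho_2$ factors through the Hecke algebra of $M_\emptyset$, which is finite over $\cO$. In situation (a) this makes $\rho_2$ modular, and we descend along the solvable extensions. In situation (b) it puts all traces of $\rho_2$ in a finite field, contradicting largeness.
\end{proof}

\subsection{Abelian Varieties}

We produce $\rho_1$ by Taylor's method \cite{Ta}. To control its ramification, we work on a complete curve in the moduli space.

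\begin{theorem}\label{two}
Suppose that $\rho_0$ is potentially Barsotti--Tate at every place above $\ell$. Then $E$ has characteristic 0. Moreover, $\rho_0$ becomes modular over a finite totally real extension in which any given finite set of places splits completely.
\end{theorem}

\begin{proof}
When the residual representation is trivial, the Barsotti--Tate lifting ring with determinant $\eps$ has at most one ordinary and one nonordinary geometric component. For odd $\ell$ see \cite[\S 2.5]{K09} and \cite{Gee}; for $\ell=2$ see \cite[\S 2]{K2}. At each place above $\ell$, choose a component on which $\rho_0$ potentially lies.

Take $n$ from Theorem \ref{lift}. Choose a totally real field $M\neq\Q$ and a prime $\mathfrak l$ with $\cO_{M,\mathfrak l}\simeq A$ in characteristic 0, or with $\cO_M/\mathfrak l^n\simeq A/t^n$ in characteristic $\ell$. Choose also an elliptic curve $J/\Q$ with complex multiplication, and a prime $\mathfrak l'$ of $M$ of degree one above a large prime $\ell'$.

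Let $Y/F_0$ classify polarized Hilbert--Blumenthal varieties for $\cO_M$, with homology lattice $\cO_M^2$, whose $\mathfrak l^n\mathfrak l'$-torsion is symplectically identified with $\rho_0/t^n\oplus J[\ell']$. This variety is smooth and geometrically connected, of dimension at least 2. Its minimal compactification has finite boundary.

It has points at each real place. Indeed, complex conjugation on the given torsion module is $SL_2$-conjugate to the reduction of $\mat1b0{-1}$ for some $b\in\cO_M$. The corresponding antiholomorphic involution of the product of upper half-planes has a fixed point.

We impose the following local conditions. Above $\ell$, we ask for good reduction which is ordinary or supersingular according to the chosen component. At the places away from $\ell$ where $\rho_0$ has infinite inertia image, we ask for toric reduction; there are no such places in characteristic $\ell$. These conditions are open. They are satisfied over finite extensions by tensor products of elliptic curves with $\cO_M$, and hence over the completions of a solvable admissible extension $F_1$.

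Intersect general hypersurfaces of large degree passing through a closed point with underlying variety $J\otimes\cO_M$. By Bertini's theorem and weak approximation, we obtain a smooth, geometrically connected, \emph{projective} curve $Y_1\subset Y_{F_1}$ with local points satisfying the above conditions, including the real ones.

Since $Y_1$ is proper, its points have potentially good reduction outside a finite set of places. At the remaining places of this set, we ask for potentially good reduction. The point $J\otimes\cO_M$ shows that this condition can be met after enlarging $F_1$.

Apply the theorem of Moret-Bailly \cite{MB} to the restriction of scalars of $Y_1$ to $F_0$. It gives a totally real $F_2/F_0$, split at the given places, and a point over $F=F_1F_2$ satisfying all our conditions. We may arrange that $F$ is admissible and is disjoint from $F_0(J[\ell'])$.

The representation $J[\ell']$ is modular over $F$ by automorphic induction, and is absolutely irreducible over $F(\zeta_{\ell'})$. Under these hypotheses, every totally odd, finitely ramified de Rham lift with weights $\{0,1\}$ is modular \cite[Theorem 1.1]{KT}. So our abelian variety is modular.

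Its $\mathfrak l$-adic Tate module $\rho_1$ is linked to $\rho_0$. Above $\ell$, this follows from the description of the components. Elsewhere, either both are potentially unramified or both are potentially extensions of $1$ by $\eps$. Each of these conditions defines a geometrically integral ring \cite[\S 2.6]{K09}, \cite[\S 2]{K2}. Theorem \ref{lift}, followed by solvable descent to $F_2$, completes the proof.
\end{proof}

\section{Universal Deformation Space}

We now assemble trianguline representations into global families. Our goal is to show that every such family reaches weight 2 with almost no increase in slope.

Let $F$ be totally real of degree $d$, and let $\psi=\eps\chi$ with $\chi$ totally even of finite order. Let $S$ be a finite set of finite places containing those above $\ell$. Fix a residual 2-dimensional pseudocharacter of $G_{F,S}$, and let $R$ be its universal deformation ring with determinant $\psi$. The points of the rigid generic fiber $\fX$ of $R$ are semisimple representations.

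Let $\cT$ and $\cW$ be the character spaces of $(F\otimes\Q_\ell)^\times$ and $(\cO_F\otimes\Z_\ell)^\times$. For $\delta=(\delta_\nu)\in\cT$, write $\kappa\in\cW$ for its restriction, and put $\slp(\delta)=v(\delta(\ell))=\sum\slp(\delta_\nu)$. The terms parameter, arithmetic, and weight 2 apply place by place. Smallness refers to this total slope.

\subsection{Finiteness}

Let $X^+\subset\fX\times\cT$ be the set of pairs $(\rho,\delta)$ admitting a nonzero map $\cR(\delta_\nu)\to D_{\rm rig}(\rho|_{G_\nu})$ for every $\nu\mid\ell$.

\begin{proposition}\label{finite}
The set $X^+$ is Zariski closed, and $X^+\to\cT$ is finite.
\end{proposition}

\begin{proof}
Locally on $\fX$, there is a proper surjective cover on which the pseudocharacter comes from a vector bundle \cite[Lemma 7.8.11]{BC}. On the cover, the condition is closed by \cite[\S 4.4]{KPX}. Its image lies in $X^+$ and contains every point of $X^+$ with $\rho$ irreducible. The reducible part is closed as well, being the finite image of a closed set of pairs of characters and parameters. So $X^+$ is closed.

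Fix an affinoid $U\subset\cT$. By \eqref{sat}, the points of $X^+$ above $U$ have parameters in finitely many translates of $U$. By Proposition \ref{bounded}, their lattices $T_x$ are $h$-bounded modulo $\ell$ at each $\nu\mid\ell$, for one $h$.

Let $J\subset R$ consist of the elements whose values at these points are all divisible by $\ell$. If $R/J$ is Artinian, then the points lie in one affinoid of the Stein space $\fX$. In that case $X^+|_U$ is affinoid and proper over $U$, hence finite.

Otherwise there is a local map $R/J\to k[[t]]$ with infinite image. After a finite extension, it gives a representation $\rho_0:G_{F,S}\to GL_2(k[[t]])$ which is generically semisimple, has infinite image, and has determinant of finite order.

Suppose that $b\in\Z_\ell[[G_{F,S}]]$ kills every $T_x/\ell T_x$. Then $\tr\rho_0(gb)=0$ for all $g$. Hence $\rho_0(b)=0$, because $\rho_0$ is generically either absolutely irreducible or a sum of distinct characters. Each $\rho_0/t^j$ is therefore a subquotient of a finite sum of modules $T_x/\ell T_x$. By Proposition \ref{BT}, $\rho_0$ is potentially Barsotti--Tate above $\ell$.

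Theorem \ref{two}, applied over the field cut out by $\chi$, shows that $\rho_0$ is not large. So it becomes a sum of characters over a finite extension. Above $\ell$, these characters have finite conductor, by Fontaine's ramification bound for finite flat group schemes killed by $\ell$ \cite{Fo}. By class field theory they have finite order, a contradiction.
\end{proof}

\subsection{Specialization to Weight 2}

At each $\nu\in S$ prime to $\ell$, fix one of the following conditions:
\begin{enumerate}
\item[(I)] $\rho|_{I_\nu}$ is isomorphic to a given representation with finite image;
\item[(II)] $\rho|_{G_\nu}$ is an extension of $\eta_\nu$ by $\eps\eta_\nu$, for a given square root $\eta_\nu$ of $\chi$.
\end{enumerate}
Each defines a closed subset of pure dimension 3 in the space of local lifts with determinant $\psi$. Let $X\subset X^+$ consist of the $(\rho,\delta)$ such that $\rho$ is irreducible, satisfies these conditions, and has $(\rho|_{G_\nu},\delta_\nu)\in X_{F_\nu}$ for all $\nu\mid\ell$. This set is closed in the locus of $X^+$ where $\rho$ is irreducible.

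\begin{proposition}\label{family}
Each $x_0\in X$ lies on an irreducible component $Z$ of $X^+$, of dimension $d$, whose points with irreducible $\rho$ lie in $X$. Moreover,
\begin{enumerate}
\item if $g\in R$ and $g(x_0)\neq0$, there is an $x\in Z$ of weight 2 with $g(x)\neq0$ and $\slp(x)<\slp(x_0)+\frac12$;
\item in any neighborhood of such an $x$, the small points whose weights $w_\sigma$ all exceed a given bound are Zariski dense in $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a point of $X$, the representation $\rho$ is totally odd and $H^0(G_F,\ad^0\rho(1))=0$. So its deformation ring, framed at $S$, has a presentation over the local lifting rings in which the number of generators minus the number of relations is at least $\#S-1-d$ \cite[\S 4.1]{K07}. The local spaces have total dimension at least $3\#S+2d$, and the frames contribute $4\#S-1$. Hence every component of $X$ has dimension at least $d$.

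For $g\in R$ and $M\geq1$, put $\beta=g\cdot\delta(\ell)^M$, and consider
\[ (\kappa,\beta^{-1}):X^+\cap\{g\neq0\}\longrightarrow\cW\times\mathbb A^1. \]
The functions $g$ and $\delta_\nu(\ell)$ have absolute value at most 1. A bound on $\beta^{-1}$ thus bounds each of them from below, and the map is finite by Proposition \ref{finite}. Its image misses $|Y|<1$, where $Y$ is the coordinate on $\mathbb A^1$. Taking $g=1$ gives $\dim X^+\leq d$, which proves the first assertion.

For (1), choose $M>2v(g(x_0))$. The image of $Z\cap\{g\neq0\}$ is a hypersurface in $\cW_0\times\mathbb A^1$, where $\cW_0$ is an open polydisc. On each closed polydisc in $\cW_0\times\mathbb A^1$, it has an equation equal to 1 along $Y=0$. As the radius in $Y$ grows, the ratios of these equations tend to 1 on bounded sets. Their limits glue to an entire equation
\[ P(\kappa,Y)=1+\sum_{j\geq1}c_j(\kappa)Y^j. \]
Since $P$ has no zeros with $|Y|<1$, every $c_j$ is bounded by 1. So $c_j\in\cO[[T_1,\dots,T_d]]$.

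The least value of $v(\beta)$ above $\kappa$ is $\min_jv(c_j(\kappa))/j$. Hence some $c_j$ has Gauss valuation at most $jv(\beta(x_0))$. It suffices to find characters $\kappa$ of weight 2 at which $v(c_j(\kappa))$ is arbitrarily close to this Gauss valuation. For then
\[ M\slp(x)\leq v(\beta(x))<M\slp(x_0)+M/2 \]
at some point $x$ above $\kappa$.

Use multiplicative coordinates $1+T_i$ adapted to the places above $\ell$, centered at $\eps$ times a character of finite order. Divide $c_j$ by a scalar so that its reduction is nonzero. For $m_1\gg m_2\gg\dots\gg m_d$, the substitution $1+T_i=(1+T)^{\ell^{m_i}}$ leaves the reduction nonzero, because its lexicographically least monomial gives the unique term of lowest degree. Now put $T=\zeta-1$, with $\zeta$ of large $\ell$-power order. The resulting characters have weight 2, and the valuations tend to zero. This proves (1).

The fibers of $Z\to\cW$ are discrete. So $x$ has arbitrarily small affinoid neighborhoods of constant slope, each of whose components is finite and surjective over a polydisc about $\kappa(x)$. The characters $\kappa(x)\prod\sigma^{n_\sigma}$, with $n_\sigma$ large and sufficiently divisible, are Zariski dense in that polydisc. This proves (2).
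\end{proof}

\section{Modularity Results}

We now compare these families with families of eigenforms.

\subsection{Overconvergent Forms}\label{forms}

Suppose that $d$ is even and $\psi=\eps$. Suppose also that the set $\Sigma$ of places of $S$ prime to $\ell$ has even cardinality, and that we impose (II) with $\eta_\nu=1$ at each of them. Let $\mathbb H$ be the quaternion algebra ramified at $\Sigma$ and at infinity. Put $\cO_\ell=\cO_F\otimes\Z_\ell$.

Let $\mathcal S_\kappa$ be the space of functions on $\mathbb H^\times\backslash(\mathbb H\otimes\mathbb A_F^\infty)^\times/(\mathbb A_F^\infty)^\times$ with the following properties. They are invariant under $\mathbb H_\nu^\times$ for $\nu\in\Sigma$ and under $GL_2(\cO_{F_\nu})$ for $\nu\notin S$. They are locally analytic at $\ell$. Finally, $\mat ab01$ acts on them by $(\kappa/\eps)(a)$ for $a\in\cO_\ell^\times$ and $b\in\cO_\ell$.

An \emph{overconvergent eigenform of finite slope} is an eigenvector $f\in\mathcal S_\kappa$ for the Hecke operators outside $S$ such that, for some $\delta\in\cT$,
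\[ U_af:=\sum_{b\in\cO_\ell/a}\mat ab01f=(\delta/\eps)(a)\,f \]
for all non-zero-divisors $a\in\cO_\ell$. It has a Galois representation $\rho_f$ with determinant $\eps$. By the construction of eigenvarieties \cite{Bu, Em06}, the pairs $(\rho_f,\delta)$ in $\fX\times\cT$ form a Zariski closed set $\cE_F$. It has pure dimension $d$ and is locally finite over $\cW$. In particular, its weight map is open.

\begin{proposition}\label{theta}
Let $\rho\in\fX$ be irreducible.
\begin{enumerate}
\item If $\rho$ is modular, satisfies {\rm(II)} at $\Sigma$, and has an arithmetic parameter $\delta$, then $(\rho,\delta)\in\cE_F$. The converse holds when $\delta$ is small.
\item If $(\rho,\delta)\in\cE_F$ and $\wt_\sigma(\delta)=0$, then $(\rho,\delta\sigma)\in\cE_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first statement follows from the Jacquet--Langlands correspondence and local-global compatibility, including at $\ell$ \cite{Sk}. Condition (II) forces a generic local component to be Steinberg.

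The rest is the familiar argument with Coleman's operator. Let $\theta_\sigma$ be the lower nilpotent element of the Lie algebra at $\sigma$. If $f$ is an eigenform with arithmetic $\delta$, then $\theta_\sigma^{2w_\sigma-1}f$ is zero or is an eigenform with character $\delta\sigma^{1-2w_\sigma}$. The operator $U_\ell$ has norm at most 1, so this form vanishes when $\delta$ is small. Then $f$ is locally algebraic, hence classical. Local-global compatibility and smallness show that $\delta$ is a parameter.

For (2), consider $\theta_\sigma:\mathcal S_{\kappa\sigma}\to\mathcal S_\kappa$. Evaluate forms at $g_i\mat10z1$, for representatives $g_i$ of the double cosets at Iwahori level. Both spaces become sums of spaces of locally analytic functions of $z$ invariant under finite groups, and $\theta_\sigma$ becomes $\partial/\partial\sigma(z)$. So $\theta_\sigma$ is surjective.

It commutes with the Hecke operators outside $S$, and $\theta_\sigma U_a=\sigma(a)U_a\theta_\sigma$. Since $U_\ell$ is compact on forms with a fixed radius of analyticity, $f$ has a preimage in a finite-dimensional generalized eigenspace of $U_\ell$. This space contains the required eigenform.
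\end{proof}

\subsection{Totally Real Fields}

For any totally odd $\rho$, the character $\eps^{-1}\det\rho$ is the product of a totally even character of finite order and a character of a free $\Z_\ell$-module quotient of $G_F$. The latter has a square root unramified outside $\ell$. So after twisting, we may assume $\det\rho=\eps\chi$ as in section 4.

\begin{proof}[Proof of Theorem \ref{B}]
The representation $\rho$ is large. After twisting and a totally real base change, we are in the setting of \S\ref{forms}. By Proposition \ref{local}(1), $\rho$ and its parameter define a point of $X$.

We prove that every $x_0\in X$ with large representation restricts to a point of $\cE_{F'}$, for some totally real $F'/F$ which is split at $S$. Here $\delta$ is restricted by composing with the norm. We use induction on the nonnegative integer $\lfloor2\slp(x_0)\rfloor$.

Choose $a,b\in G_F$ such that
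\[ g=\tr(a^{60}b^{60}a^{-60}b^{-60})-2\in R \]
is nonzero at $x_0$. This function vanishes at every semisimple representation which is not large. Take $Z$ and $x=(\rho_x,\delta)$ from Proposition \ref{family}. Then $\rho_x$ is large and $x\in X$.

We first show that $x$ restricts to a point of some $\cE_{F'}$. If $\delta$ is a parameter of $\rho_x$, then $\rho_x$ is potentially Barsotti--Tate. In this case we apply Theorem \ref{two} and Proposition \ref{theta}(1).

Otherwise, by \eqref{sat} and \eqref{jump}, $\rho_x$ has a parameter $\delta'=\delta\prod_{\sigma\in J}\sigma^{-1}$ with $J$ nonempty. The point $(\rho_x,\delta')$ lies in $X$ and has slope less than $\slp(x_0)-\frac12$. By induction, it restricts to a point of some $\cE_{F'}$. Apply Proposition \ref{theta}(2) at each embedding above $J$ to reach the same conclusion for $x$.

It remains to spread this along $Z$. Take $n$ from Theorem \ref{lift} for $\rho_0=\rho_x|_{G_{F'}}$. Near an irreducible point, pseudocharacters come from a family of representations. So all points close to $\rho_0$ have representatives congruent to it modulo $t^n$.

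Let $x_2\in Z$ be an arithmetic point close to $x$, with large weights. Since the weight map is open, there is an $x_1\in\cE_{F'}$, close to the restriction of $x$, with the same character on units as the restriction of $x_2$. The slope is locally constant, so both points are small over $F'$. By Proposition \ref{theta}(1), $\rho_{x_1}$ is modular.

The two representations are linked. Above $\ell$ this is Proposition \ref{local}(2), which applies because $F'/F$ is split there. At $\Sigma$ it follows from (II), and elsewhere both are unramified. By Theorem \ref{lift}, $\rho_{x_2}|_{G_{F'}}$ is modular, so $x_2$ restricts to a point of $\cE_{F'}$.

Such points $x_2$ are Zariski dense in $Z$ by Proposition \ref{family}(2). Since $\cE_{F'}$ is closed, it contains the restriction of all of $Z$, and in particular that of $x_0$.
\end{proof}

\subsection{The Rational Field}

We use the classical Fontaine--Mazur theorem in the following form. An odd, irreducible, finitely ramified 2-dimensional representation of $G_\Q$ which is de Rham at $\ell$ with distinct weights is a twist of the representation of a classical cusp form. For odd $\ell$ see \cite[Theorem 1.0.2]{Zh}, which completes \cite{Pan} and the work cited there. For $\ell=2$ see \cite{OA1}.

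\begin{proof}[Proof of Theorem \ref{A}]
Let $N$ be the prime-to-$\ell$ conductor of $\rho$. Twist by a character unramified outside $\ell$ so that $\det\rho=\psi=\eps\chi$. At each prime dividing $N$, impose the condition (I) satisfied by $\rho$ if inertia has finite image, and the condition (II) otherwise. Every point of $X$ then has prime-to-$\ell$ conductor dividing $N$.

By Proposition \ref{local}(1), $\rho$ and any one of its parameters define a point $x_0\in X$. Let $Z$ be the curve through $x_0$ given by Proposition \ref{family}. Its small points with irreducible representation are Zariski dense. They are potentially crystalline with distinct weights, so they are classically modular.

Twist each point $(\rho',\delta)$ of $Z$ by the character of $\text{Gal}(\Q(\mu_{\ell^\infty})/\Q)$ which turns the quotient parameter $\psi/\delta$ into an unramified character $\delta_0$. This operation is analytic. At the dense set of points above, it gives $\rho_f$ for a classical cuspidal eigenform $f$ of tame level $N$ with $U_\ell$-eigenvalue $\delta_0(\ell)^{-1}$.

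The cuspidal eigencurve of tame level $N$ has closed image in the product of the space of pseudocharacters with $\mathbb G_m$; see \cite{CM, Bu}. This image therefore contains the twist of every point of $Z$, including $x_0$. We obtain the required overconvergent cusp form.

If the original $\rho|_{G_\ell}$ has an unramified quotient of rank one, use the corresponding parameter. The two twists then cancel, and $\delta_0(\ell)$ is a unit. Hence $\rho\simeq\rho_f$ with $f$ ordinary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, and R.~Taylor. A family of Calabi--Yau varieties and potential automorphy II. {\em Publ. RIMS}, 47, 2011.

\bibitem{BC} J.~Bella\"iche and G.~Chenevier. Families of Galois representations and Selmer groups. {\em Ast\'erisque}, 324, 2009.

\bibitem{Be} R.~Bellovin. Modularity of trianguline Galois representations. {\em Forum Math. Sigma}, 12:e3, 2024.

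\bibitem{BHS1} C.~Breuil, E.~Hellmann, and B.~Schraen. Une interpr\'etation modulaire de la vari\'et\'e trianguline. {\em Math. Ann.}, 367, 2017.

\bibitem{BHS3} C.~Breuil, E.~Hellmann, and B.~Schraen. A local model for the trianguline variety and applications. {\em Publ. Math. IH\'ES}, 130, 2019.

\bibitem{Bu} K.~Buzzard. Eigenvarieties. In {\em $L$-functions and Galois representations}. Cambridge University Press, 2007.

\bibitem{Ch} G.~Chenevier. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In {\em Automorphic forms and Galois representations}, vol.~1. Cambridge University Press, 2014.

\bibitem{CM} R.~Coleman and B.~Mazur. The eigencurve. In {\em Galois representations in arithmetic algebraic geometry}. Cambridge University Press, 1998.

\bibitem{Co} P.~Colmez. Espaces vectoriels de dimension finie et repr\'esentations de de Rham. {\em Ast\'erisque}, 319, 2008.

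\bibitem{Em06} M.~Emerton. On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms. {\em Invent. Math.}, 164, 2006.

\bibitem{Em11} M.~Emerton. Local-global compatibility in the $p$-adic Langlands programme for $GL_{2/\Q}$. Preprint, 2011.

\bibitem{EG} M.~Emerton and T.~Gee. {\em Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}. Princeton University Press, 2023.

\bibitem{EGPZ} M.~Emerton, T.~Gee, L.~Pan, and X.~Zhu. Prescribed lifts of 2-dimensional representations. arXiv:2606.25485.

\bibitem{FKP} N.~Fakhruddin, C.~Khare, and S.~Patrikis. Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations. {\em Duke Math. J.}, 170, 2021.

\bibitem{Fo} J.-M. Fontaine. Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$. {\em Invent. Math.}, 81, 1985.

\bibitem{Fr} M.~Fruttidoro. Non-regular trianguline representations. arXiv:2310.19499.

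\bibitem{Gee} T.~Gee. A modularity lifting theorem for weight two Hilbert modular forms. {\em Math. Res. Lett.}, 13, 2006; erratum, 16, 2009.

\bibitem{Go} E.~H. Goins. On the modularity of wildly ramified Galois representations. arXiv preprint, 2004.

\bibitem{JN} C.~Johansson and J.~Newton. Parallel weight 2 points on Hilbert modular eigenvarieties and the parity conjecture. {\em Forum Math. Sigma}, 7, 2019.

\bibitem{KL} K.~Kedlaya and R.~Liu. On families of $(\varphi,\Gamma)$-modules. {\em Algebra Number Theory}, 4, 2010.

\bibitem{KPX} K.~Kedlaya, J.~Pottharst, and L.~Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. {\em J. Amer. Math. Soc.}, 27, 2014.

\bibitem{Kh} C.~Khare. Modularity of $p$-adic Galois representations via $p$-adic approximations. {\em J. Th\'eor. Nombres Bordeaux}, 16, 2004.

\bibitem{KT} C.~Khare and J.~Thorne. Automorphy of some residually $S_5$ Galois representations. {\em Math. Z.}, 286, 2017.

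\bibitem{KW} C.~Khare and J.-P. Wintenberger. Serre's modularity conjecture (II). {\em Invent. Math.}, 178, 2009.

\bibitem{K03} M.~Kisin. Overconvergent modular forms and the Fontaine--Mazur conjecture. {\em Invent. Math.}, 153, 2003.

\bibitem{K07} M.~Kisin. Modularity of 2-dimensional Galois representations. In {\em Current developments in mathematics, 2005}. International Press, 2007.

\bibitem{K08} M.~Kisin. Potentially semi-stable deformation rings. {\em J. Amer. Math. Soc.}, 21, 2008.

\bibitem{K09} M.~Kisin. Moduli of finite flat group schemes, and modularity. {\em Ann. of Math.}, 170, 2009.

\bibitem{K2} M.~Kisin. Modularity of 2-adic Barsotti--Tate representations. {\em Invent. Math.}, 178, 2009.

\bibitem{Liu} T.~Liu. Torsion $p$-adic Galois representations and a conjecture of Fontaine. {\em Ann. Sci. \'Ecole Norm. Sup.}, 40, 2007.

\bibitem{MB} L.~Moret-Bailly. Groupes de Picard et probl\`emes de Skolem II. {\em Ann. Sci. \'Ecole Norm. Sup.}, 22, 1989.

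\bibitem{NT} J.~Newton and J.~Thorne. Adjoint Selmer groups of automorphic Galois representations of unitary type. {\em J. Eur. Math. Soc.}, 25, 2023.

\bibitem{OA1} OpenAI. Fontaine--Mazur modularity at the prime 2. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{OA2} OpenAI. Unrestricted pro-modularity at the prime two. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Pan} L.~Pan. The Fontaine--Mazur conjecture in the residually reducible case. {\em J. Amer. Math. Soc.}, 35, 2022.

\bibitem{Sk} C.~Skinner. A note on the $p$-adic Galois representations attached to Hilbert modular forms. {\em Doc. Math.}, 14, 2009.

\bibitem{SW} C.~Skinner and A.~Wiles. Residually reducible representations and modular forms. {\em Publ. Math. IH\'ES}, 89, 1999.

\bibitem{Ta} R.~Taylor. Remarks on a conjecture of Fontaine and Mazur. {\em J. Inst. Math. Jussieu}, 1, 2002.

\bibitem{Th} J.~Thorne. Towards the Fontaine--Mazur conjecture for $GL(2)$. arXiv:2608.07186.

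\bibitem{Zh} X.~Zhang. On the Fontaine--Mazur conjecture for $p=3$. arXiv:2412.06812.

\end{thebibliography}

\end{document}
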